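\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\IG}{IG}

\title{The correlation length of the delocalised $\HH^{2|2}$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The $\HH^{2|2}$ model is a supersymmetric spin system that models
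  the Anderson transition. Its two-point function in an external field
  $h$ is the Green's function of the vertex-reinforced jump process
  killed at rate $h$. Bauerschmidt, Helmuth and Swan showed that this
  function decays exponentially at a rate at least of order $h$, and
  recorded the conjecture that in dimensions $d\geq 3$ the true rate is
  asymptotic to $c\sqrt h$. We prove this conjecture at every
  temperature at which the jump process is transient.

  More precisely, the two-point function is described at all large
  distances by the diffusion propagator $(-\sigma^2\Delta+h)^{-1}$. It
  is asymptotic to the propagator up to the scale $h^{-1/2}$, and has
  the same exponential rate to leading order beyond that scale. As
  applications we identify the mass gap of the horospherical field, and
  show that the jump process has Gaussian moderate deviations on all
  scales between the diffusive and the ballistic one.
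\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $\HH^{2|2}$ model is a spin system with values in a supersymmetric
extension of the hyperbolic plane. It was introduced by
Zirnbauer~\cite{Zir} as a simplification of the sigma models for
disordered conductors. Its two-point function in an external field $h$
is the analogue of the averaged squared resolvent of a random
Hamiltonian, and in a conductor this quantity should behave like the
diffusion propagator $(-\sigma^2\Delta+h)^{-1}$. The model has a
localised phase at high temperatures~\cite{DS} and, when $d\geq3$, a
delocalised phase at low temperatures~\cite{DSZ}. It is also tied by
exact identities to the vertex-reinforced jump process
(VRJP)~\cite{ST,BHS19,BHS}.

Bauerschmidt, Helmuth and Swan used one of these identities, an
isomorphism theorem, to show that the two-point function decays
exponentially at a rate at least of order $h$
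\cite[Theorem~8.1]{BHS}. They recorded the conjecture that on $\Z^d$,
$d\geq 3$, the rate is asymptotic to $c\sqrt h$ as $h\downarrow0$
\cite[Remark~8.2]{BHS}. This is a statement about the delocalised phase,
since at high temperatures the rate stays bounded away from zero. This
article proves the conjecture whenever the VRJP is transient. The
results are the following.
\begin{itemize}
\item Pointwise asymptotics for the two-point function that are uniform
  in the distance and in the field. They show that the correlation
  length is $(1+o(1))\sigma/\sqrt h$, where $\sigma^2$ is an effective
  conductivity.
\item Exponential decay, at this same rate, of the truncated
  correlations of all local Lipschitz observables of the horospherical
  field.
\item Gaussian moderate deviations for the distance reached by the VRJP
  in time $t$, in the whole range $\sqrt t\ll R\ll t$.
\end{itemize}

\subsection{The two-point function}

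Let $d\geq3$ and $\beta>0$. The VRJP on $\Z^d$ is the process $X_t$ that
jumps from its current position to a neighbour $j$ at rate
$\beta L^j_t$, where
\begin{equation}
  L^j_t = 1+\int_0^t 1_{X_s=j}\,ds .
\end{equation}
Write $\mathbb P_0$ and $\mathbb E_0$ for its law and expectation when
$X_0=0$. The VRJP is either almost surely recurrent or almost surely
transient~\cite{SZ}, and there is a $\beta_c\in(0,\infty)$ such that it
is recurrent for $\beta<\beta_c$ and transient for
$\beta>\beta_c$~\cite{Pou}. For $h\geq0$ let
\begin{equation}
  \label{eq:Gamma}
  \Gamma_h(j) = \int_0^\infty \mathbb P_0(X_t=j)\,e^{-ht}\,dt .
\end{equation}
On a finite graph the right-hand side is the two-point function
$[x_0x_j]_{\beta,h}$ of the $\HH^{2|2}$ model at inverse temperature
$\beta$ and field $h>0$ \cite[Theorem~5.6]{BHS}. Thus $\Gamma_h$ is the
infinite-volume two-point function.

Given $\sigma>0$, let $Y_h$ be the Green's function of
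$-\sigma^2\Delta+h$ on $\R^d$, and let
\begin{equation}
  m=m(h)=\sqrt h/\sigma
\end{equation}
be its decay rate. For example, $Y_h(x)=e^{-m|x|}/(4\pi\sigma^2|x|)$ when
$d=3$.

\begin{theorem}
  \label{thm:main}
  Let $d\geq3$, and let $\beta$ be such that the VRJP on $\Z^d$ is
  transient. There is a $\sigma\in(0,\infty)$ with the following
  property. For every $\eps>0$ there are $h_0>0$ and $R_0<\infty$ such
  that
  \begin{equation}
    \label{eq:main}
    \Bigl|\log\frac{\Gamma_h(j)}{Y_h(j)}\Bigr|\leq \eps\,(1+m|j|)
    \qquad\text{for all } 0\leq h\leq h_0 \text{ and } |j|\geq R_0 .
  \end{equation}
  In particular, as $h\downarrow0$,
  \begin{equation}
    \label{eq:mass}
    \liminf_{|j|\to\infty}\frac{-\log\Gamma_h(j)}{|j|}
    \;\sim\;
    \limsup_{|j|\to\infty}\frac{-\log\Gamma_h(j)}{|j|}
    \;\sim\;\frac{\sqrt h}{\sigma}.
  \end{equation}
\end{theorem}

The constant $\sigma$ is defined in \eqref{eq:sigma}. The hypothesis on
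$\beta$ is necessary for \eqref{eq:main}, since $\Gamma_0$ is infinite in
the recurrent case. By dominated convergence, \eqref{eq:main} also gives
the diffusion pole in its usual Fourier form: for $p\in\R^d$,
\begin{equation}
  \lim_{h\downarrow0}\; h\sum_{j}e^{i\sqrt h\,p\cdot j}\,\Gamma_h(j)
  =\frac1{1+\sigma^2|p|^2}.
\end{equation}

\subsection{Mass gap and moderate deviations}

In horospherical coordinates the $\HH^{2|2}$ model has a real marginal
$(t_i)$ whose law is a probability measure~\cite{DSZ}. Let
$\psi^h=(e^{t_i})_{i\in\Z^d}$ be the infinite-volume limit of this field
with wired boundary conditions; it is constructed in
Section~\ref{sec:moments}. It satisfies
$\Cov(\psi^h_0,\psi^h_j)=\Gamma_h(j)$. The next theorem says that, to
leading order, no local observable has slower decay.

\begin{theorem}
  \label{thm:gap}
  In the setting of Theorem~\ref{thm:main}, let $\eps>0$ and let $h>0$ be
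  small enough. If $F$ and $F'$ are Lipschitz functions of finitely many
  coordinates, there is a $C=C(\eps,h,F,F')$ such that
  \begin{equation}
    \bigl|\Cov\bigl(F(\psi^h),F'(\psi^h_{j+\cdot})\bigr)\bigr|
    \leq Ce^{-(1-\eps)m|j|},\qquad j\in\Z^d .
  \end{equation}
\end{theorem}

For the walk itself we obtain the following.

\begin{theorem}
  \label{thm:mdp}
  In the setting of Theorem~\ref{thm:main}, suppose that $R=R(t)$
  satisfies $R/\sqrt t\to\infty$ and $R/t\to0$ as $t\to\infty$. Then
  \begin{equation}
    \lim_{t\to\infty}\frac{t}{R^2}
    \log\mathbb P_0\Bigl(\max_{s\leq t}|X_s|\geq R\Bigr)
    =-\frac1{4\sigma^2}.
  \end{equation}
\end{theorem}

\subsection{Proof ideas}

The two-point function is an averaged Green's function for a walk among
the random conductances $\beta\psi^h_i\psi^h_j$. In \eqref{eq:mass} the
distance tends to infinity before $h$ tends to zero. The quantity being
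averaged is then exponentially small, and its mean could be dominated by
rare environments. A central limit theorem does not exclude this.
Moreover, the correlations of the environment are given by $\Gamma_h$
itself, so their decay cannot be assumed.

We work with the random Schr\"odinger operator $H^h$ of Sabot, Tarr\`es
and Zeng, for which $H^h\psi^h=h$. Its potential has range of dependence
one, and turning on the field amounts to adding a sparse independent
potential. We first prove that $H^h$ homogenises on the scale $h^{-1/2}$.
The added potential is not small pointwise, and its effective strength is
found by comparison with the exact solution $\psi^h$.

To pass to larger distances, we call a block \emph{good} if \emph{some}
positive solution of $H^h\varphi=h$ in the block satisfies the estimates
that homogenisation gives for $\psi^h$. This event is likely because
$\psi^h$ is such a solution. It depends only on the potential in the
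block, so separated blocks are good independently. An exact exponential
moment bound controls the ratio $\psi^h/\varphi$ in many blocks at once.
The two bounds in \eqref{eq:mass} then follow from a Peierls argument and
a chaining argument.

\subsection{Structure of this article}

Section~\ref{sec:rep} recalls the Schr\"odinger representation, and
Section~\ref{sec:moments} proves the moment bounds that allow us to treat
the whole transient phase. Section~\ref{sec:hom} concerns distances up to
order $h^{-1/2}$. Section~\ref{sec:decay} concerns larger distances and
completes the proof of Theorem~\ref{thm:main}. The two applications are in
Sections~\ref{sec:gap} and~\ref{sec:mdp}. Appendix~\ref{app:max} proves a
deterministic local maximum principle.

\subsection{Related literature and future directions}

\paragraph{Related literature}
Disertori, Spencer and Zirnbauer~\cite{DSZ} proved `quasi-diffusive'
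bounds on the quadratic form of $\Gamma_h$ for large $\beta$. They noted
that optimal bounds would need percolation properties of the field that
their estimates do not provide. For $h=0$ and large $\beta$, Sabot and
Zeng~\cite{SZ} proved a functional central limit theorem, and
G\'erard~\cite{Ger} used quenched Green's function asymptotics to study
the Martin boundary. Rapenne~\cite{Rap} proved that the field is uniformly
integrable in the transient phase. Berger, Legrand, Poudevigne and
Sabot~\cite{BLPS} bounded all of its moments for $d\geq4$ above the slab
critical point. We need such bounds under the assumption of transience
alone, and derive them from Poudevigne's monotonicity
theorem~\cite{Pou}. The restarting argument used for this is similar in
spirit to that of Junk~\cite{Junk} for directed polymers.

The homogenisation step uses the corrector of Andres, Deuschel and
Slowik~\cite{ADS15}, and a variant of the maximal inequalities
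of~\cite{ADS15,ADS16}. Identifying an effective potential through a
special solution is an idea of Cioranescu and Murat~\cite{CM}.
Square-root asymptotics for the Lyapunov exponents of simple random walk
in a small non-negative i.i.d.\ potential were proved
in~\cite{KMZ,MM1,MM2}. In the present problem the environment remains
random, degenerate and long-range correlated at $h=0$.

\paragraph{Future directions}
Our argument gives no rate of convergence in \eqref{eq:mass}, and it does
not give a local limit theorem for the VRJP at a fixed time. It also says
nothing about recurrent values of $\beta$. At the critical point, scaling
theory suggests a correlation length of order $h^{-1/d}$.

\subsection{Notation and conventions}

From now on $d\geq3$ and $\beta$ are fixed, and the VRJP is transient.
Constants may depend on $d$ and $\beta$. We write $|\cdot|$ for the
Euclidean norm, $B(x,r)=\{y\in\Z^d:|y-x|<r\}$, and $\partial S$ for the
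set of vertices outside $S$ with a neighbour in $S$. The average of $f$
over $S$ is $\av_S f$, and $\sum_{ij}$ is a sum over unordered edges. For
a positive function $\varphi$ let
\begin{equation}
  (\cD_\varphi u)_i=\beta\sum_{j\sim i}\varphi_i\varphi_j(u_i-u_j),
  \qquad
  N(\varphi,S)=\av_S\bigl(\varphi^{4d}+\varphi^{-4d}\bigr).
\end{equation}
The \emph{maximum principle} is the fact that
$(\cD_\varphi+h\varphi)u\leq0$ in a finite set $S$ implies
$u\leq\max_{\partial S}u_+$ in $S$. We also use the following identity,
which can be checked edge by edge. If $c_{ij}=\beta\varphi_i\varphi_j$ and
$\theta$ has finite support, then
\begin{equation}
  \label{eq:energy}
  \sum_{ij}c_{ij}(\theta_iu_i-\theta_ju_j)^2
  =\sum_i\theta_i^2u_i(\cD_\varphi u)_i
  +\sum_{ij}c_{ij}u_iu_j(\theta_i-\theta_j)^2 .
\end{equation}

\section{The random Schr\"odinger representation}
\label{sec:rep}

This section states the known facts about the model that are used below.
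We write $\bP$, $\bE$ and $\|\cdot\|_p$ for probability, expectation and
$L^p$ norms with respect to the random potential.

\subsection{Finite graphs}

Let $U$ be a finite set with symmetric edge weights $w_{ij}\geq0$,
$w_{ii}=0$, and vertex weights $\eta_i\geq0$. We regard $\eta_i$ as the
weight of an edge from $i$ to an extra vertex $\dagger$, and assume that
the resulting graph is connected. The VRJP with weights $(w,\eta)$ jumps
from $i$ to $j$ at rate $w_{ij}L^j_t$, and is killed at rate $\eta_i$.

For $V\in\R^U$ let $H=\operatorname{diag}(V)-w$, $G=H^{-1}$ and
$\psi=G\eta$. Then
\begin{equation}
  \label{eq:nu}
  \nu^{w,\eta}(dV)=1_{H>0}\,
  \exp\Bigl(-\tfrac12(1,H1)-\tfrac12(\eta,G\eta)+(\eta,1)\Bigr)
  \frac{dV}{\sqrt{(2\pi)^{|U|}\det H}}
\end{equation}
is a probability measure, under which $\log\psi$ is the horospherical
field of the $\HH^{2|2}$ model with weights $(w,\eta)$~\cite{STZ,SZ,LW}.
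It has the following properties.

\begin{enumerate}
\item[(P1)] \emph{Laplace transform}~\cite{STZ,SZ}. For $\lambda\geq0$ and
  $s_i=\sqrt{1+\lambda_i}$,
  \[
    \bE e^{-(\lambda,V)/2}
    =\exp\Bigl(-\sum_{ij}w_{ij}(s_is_j-1)-\sum_i\eta_i(s_i-1)\Bigr)
    \prod_i s_i^{-1}.
  \]
\item[(P2)] \emph{Restriction and conditioning}~\cite{SZ,LW}. Let
  $U=S\sqcup T$. The law of $V_S$ is $\nu^{w_{SS},\,\eta_S+w_{ST}1}$. Given
  $V_S$, the pair $(G_{TT},\psi_T)$ is distributed as $(G,\psi)$ for the
  weights
  \[
    \check w_{ij}=w_{ij}+(w_{TS}H_{SS}^{-1}w_{ST})_{ij}\quad(i\neq j),
    \qquad
    \check\eta=\eta_T+w_{TS}H_{SS}^{-1}\eta_S .
  \]
\item[(P3)] \emph{Ward identities}~\cite{SZ,DMR}. $\bE\psi_i=1$ and
  $\bE\psi_i\psi_j=1+\bE G(i,j)$.
\item[(P4)] \emph{Mixture representation}~\cite{ST,STZ}. Start the VRJP at
  $o\in U$, and change time so that the time spent at $i$ is
  $(L^i)^2-1$. The result is a mixture of Markov chains with jump rates
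  $\frac12w_{ij}\psi_j/\psi_i$ and killing rates $\frac12\eta_i/\psi_i$.
  The mixing measure is $\psi_o\,\nu^{w,\eta}(dV)$. Such a chain, started at
  $i$, spends expected time $2G(i,j)\psi_j/\psi_i$ at $j$.
\item[(P5)] \emph{Monotonicity}~\cite[Section~1.2]{Pou}. Let $f\geq0$ be
  convex and $a_i\geq0$. Then $\bE f(\sum_ia_i\psi_i)$ does not increase
  when entries of $w$ or $\eta$ are increased. Nor does it increase when two
  vertices are merged, their weights and their coefficients $a_i$ being
  added.
\end{enumerate}

Let $\IG(k)$ denote an inverse Gaussian variable with density
$\sqrt{k/(2\pi x^3)}\,e^{-k(x-1)^2/(2x)}$. Apply (P2) with $T=\{o\}$, and
call $K=\check\eta_o$ the \emph{effective weight} of $o$. Given $K$, the
variable $\psi_o$ is $\IG(K)$, and $G(o,o)=\psi_o/K$. The form of the
density gives
\begin{equation}
  \label{eq:sym}
  \bE\bigl[\psi_o f(\psi_o,K)\bigr]=\bE\bigl[f(1/\psi_o,K)\bigr],
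  \qquad f\geq0 .
\end{equation}
If the graph on $U\cup\{\dagger\}$ is a tree, then the density of the
horospherical field~\cite{DSZ,ST} factorises over edges. With
$\psi_\dagger=1$, the ratios $\psi_j/\psi_i$ along the edges oriented away
from $\dagger$ are then independent, and the ratio along an edge of weight
$k$ is $\IG(k)$.

\subsection{The lattice}

For finite $U\subset\Z^d$ put weight $\beta$ on the edges inside $U$, and
let $\eta^U_i$ be $\beta$ times the number of neighbours of $i$ outside
$U$. By (P2) there is a stationary field $V^0$ on $\Z^d$ with marginals
$\nu^{\beta,\eta^U}$. Independently of $V^0$, let $(\zeta_i^h)_{h\geq0}$,
$i\in\Z^d$, be independent subordinators with
\begin{equation}
  \bE e^{-\lambda\zeta_i^h/2}=e^{-h(\sqrt{1+\lambda}-1)},
  \qquad\text{and set}\qquad V^h=V^0+\zeta^h .
\end{equation}
By (P1), $V^h_U$ has law $\nu^{\beta,\eta^U+h}$, and the restrictions of
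$V^h$ to sets at mutual distance greater than one are independent.

Let $(H^hf)_i=V^h_if_i-\beta\sum_{j\sim i}f_j$. Let $G^h_U$ be the inverse
of the restriction of $H^h$ to $U$, extended by zero. It has the expansion
\begin{equation}
  \label{eq:paths}
  G_U^h(i,j)=\sum_{\gamma}\frac{\beta^{n}}{V^h_{\gamma_0}\cdots V^h_{\gamma_n}}
\end{equation}
over nearest-neighbour paths $\gamma=(\gamma_0,\dots,\gamma_n)$ from $i$ to
$j$ in $U$. Let $G^h$ be the increasing limit of $G_U^h$ as
$U\uparrow\Z^d$.

By (P2) and (P3), the fields $\psi^{h,U}=G^h_U(\eta^U+h)$, extended by $1$
outside $U$, form a martingale in $U$ for the $\sigma$-algebras generated
by $V^h_U$. Sabot and Zeng~\cite{SZ} proved that the limit $\psi$ of
$\psi^{0,U}$ along boxes is stationary and ergodic, and that it is almost
surely positive exactly when the VRJP is transient.

\begin{lemma}
  \label{lem:rep}
  Let $\tau_U$ be the exit time of the VRJP from a finite set $U\ni0$. For
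  $h\geq0$,
  \begin{equation}
    \int_0^\infty\mathbb P_0(X_t=j,\,t<\tau_U)\,e^{-ht}\,dt=\bE G^h_U(0,j),
    \qquad \Gamma_h(j)=\bE G^h(0,j).
  \end{equation}
\end{lemma}

\begin{proof}
  Let $h>0$, $j\in U$ and $\eta=\eta^U+h$. The VRJP killed at rate $h$ and
  on leaving $U$ is the VRJP with weights $(\beta,\eta)$. The probability
  that it is killed from $j$ is $\eta_j$ times the integral. By (P4) this
  probability is also $\eta_j\bE G^h_U(0,j)$. The remaining claims follow by
  monotone convergence.
\end{proof}

\section{Moments of the horospherical field}
\label{sec:moments}

In this section we show that transience implies bounds on all moments of
the field. We then construct $\psi^h$ and compare it with $\psi$.

\subsection{Moment bounds}

\begin{proposition}
  \label{prop:moments}
  For every $p\in\R$, $\bE(\psi_i^{h,U})^p$ is bounded uniformly in $i$,
  $U$ and $h\geq0$.
\end{proposition}

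\begin{proof}
  By \eqref{eq:sym} the moments of orders $p$ and $1-p$ agree, so we may
  take $p$ to be a positive integer. By (P5), stationarity and the
  martingale property, we may take $h=0$, $i=0$ and $U$ large.

  \smallskip\noindent\emph{Step 1.}
  By \eqref{eq:sym},
  $\bE[\psi_0^{0,U};\psi_0^{0,U}>M]=\bP(\psi_0^{0,U}<1/M)$. Since
  $\psi_0>0$, the martingale is uniformly integrable, as in~\cite{Rap}.
  Hence $\bE\psi_0=1$ and $\psi^{0,U}=\bE[\psi\,|\,V^0_U]$. Let
  $B=B(0,r)\subset U$. By Jensen's inequality and the ergodic theorem,
  \begin{equation}
    \bE\bigl|\av_B\psi^{0,U}-1\bigr|\leq\bE\bigl|\av_B\psi-1\bigr|=:a_r,
    \qquad \lim_{r\to\infty}a_r=0 .
  \end{equation}
  Merge $B$ into a single vertex $o$, and call the resulting weights
  $(w,\eta)$. By (P5), $\bE|\psi_o-1|\leq a_r$ for all weights
  $(w',\eta')\geq(w,\eta)$ on the merged graph. There is an absolute $c>0$
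  with $\bE|\IG(k)-1|\geq ce^{-k}$ for all $k>0$. Indeed, the left-hand side
  is positive and continuous, tends to $2$ as $k\to0$, and is of order
  $k^{-1/2}$ as $k\to\infty$. We can therefore fix $r$, independently of $U$,
  so that the effective weight of $o$ satisfies
  \begin{equation}
    \label{eq:small}
    \bE e^{-K}\leq 2^{-p-1}\qquad\text{for all weights }(w',\eta')\geq(w,\eta).
  \end{equation}

  \smallskip\noindent\emph{Step 2.}
  Start the VRJP on the merged graph at $o$, and let $\Lambda$ be the value
  of $L^o$ when it is killed. By (P4), in a given environment $\Lambda^2-1$
  is exponential with mean $2\psi_o/K$. Using \eqref{eq:sym} and the Laplace
  transform of $\IG(K)$, we find that for any weights and any $s\geq1$,
  \begin{equation}
    \label{eq:Lambda}
    \mathbb P_o(\Lambda>s)=\bE\bigl[\psi_oe^{-(s^2-1)K/(2\psi_o)}\bigr]
    =\bE e^{-(s^2-1)K\psi_o/2}=\bE e^{-(s-1)K}.
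  \end{equation}

  Now use the weights $(w,\eta)$, and suppose that $L^o$ reaches $2^k$
  before the walk is killed. At that moment the walk is at $o$, and its
  local times are some $l_i\geq1$. From then on, measure time at $i$ in units
  of $l_i$. The walk becomes a VRJP with local times $L^i/l_i$ and weights
  $w'_{ij}=w_{ij}l_il_j$, $\eta'_i=\eta_il_i$. These weights dominate
  $(w,\eta)$. By \eqref{eq:small} and \eqref{eq:Lambda}, the conditional
  probability that $\Lambda>2^{k+1}$ is at most $2^{-p-1}$. Thus
  \[
    \bP(K\leq2^{-k})\leq e\,\bE e^{-(2^k-1)K}=e\,\mathbb P_o(\Lambda>2^k)
    \leq e\,2^{-(p+1)k},
  \]
  and $\bE K^{-p}$ is bounded uniformly in $U$.

  \smallskip\noindent\emph{Step 3.}
  Return to the original graph, and condition on $V^0_{U\setminus B}$. By
  (P2) the field on $B$ has weights $(\check w,\check\eta)$, with
  $\check w\geq\beta$ on the edges of $B$. Also by (P2), the potential on
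  $U\setminus B$ has the same law in the original and the merged graph.
  Hence $K'=\sum_{y\in B}\check\eta_y$ has the law of $K$. Choose $y$ with
  $\check\eta_y\geq K'/|B|$. Decrease the weights so that only a spanning
  tree of $B$ with weights $\beta$ remains, together with the edge
  $y\dagger$ with weight $K'/|B|$. By (P5) and the description of the field
  on a tree,
  \[
    \bE\bigl[(\psi_0^{0,U})^p\,\big|\,V^0_{U\setminus B}\bigr]
    \leq \mu_p(\beta)^{|B|}\,\mu_p(K'/|B|),\qquad \mu_p(k)=\bE\IG(k)^p .
  \]
  Since $\mu_p(k)$ is a polynomial of degree $p-1$ in $1/k$, Step 2 completes
  the proof.
\end{proof}

\subsection{The infinite-volume field}

By Proposition~\ref{prop:moments}, $\psi^{h,U}$ converges in every $L^p$ to
a positive field $\psi^h$, with $\psi^0=\psi$. All positive and negative
moments of $\psi^h_i$ are bounded uniformly in $h$. The limit does not
depend on the exhaustion, so $(\psi,\psi^h)$ is jointly stationary.
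Moreover,
\begin{equation}
  \label{eq:ward}
  H^h\psi^h=h,\qquad \bE\psi^h_0=1,\qquad
  \bE\psi^h_0\psi^h_j=1+\Gamma_h(j).
\end{equation}
In particular $G^h$ is almost surely finite.

\begin{corollary}
  \label{cor:field}
  \begin{enumerate}
  \item[(a)] As $h\downarrow0$, $(\psi^h_0/\psi_0)^{\pm1}\to1$ in $L^p$ for
    all $p<\infty$.
  \item[(b)] For every finite $S\subset\Z^d$,
    $\bP(\av_S\psi^h>4)\leq e^{-h|S|}$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  (a) Use the martingale property, (P3), and then \eqref{eq:paths} with
  $V^h\geq V^0$:
  \[
    \|\psi_0^h-\psi_0^{h,U}\|_2^2=\bE(G^h-G^h_U)(0,0)\leq\bE(G^0-G^0_U)(0,0).
  \]
  The right-hand side tends to zero as $U\uparrow\Z^d$, because
  $\bE G^0(0,0)<\infty$. For fixed $U$ we have
  $\psi_0^{h,U}\to\psi_0^{0,U}$ almost surely. Hence $\psi^h_0\to\psi_0$ in
  probability, and the moment bounds give the claim.

  (b) Let $U\supset S$, $\eta=\eta^U+h$ and $\lambda=h1_S$. Since
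  $\nu^{\beta,\eta-\lambda}$ is a probability measure, \eqref{eq:nu} gives
  \[
    \bE\exp\bigl((\lambda,\psi^{h,U})-\tfrac12(\lambda,G^h_U\lambda)\bigr)
    =e^{h|S|}.
  \]
  As $\lambda\leq\eta$ we have $G_U^h\lambda\leq\psi^{h,U}$. By Fatou's
  lemma, $\bE\exp(\frac h2\sum_{i\in S}\psi^h_i)\leq e^{h|S|}$. Now apply
  Markov's inequality.
\end{proof}

\section{Homogenisation up to the correlation length}
\label{sec:hom}

In this section we determine $G^h$ at distances up to order $h^{-1/2}$.
Wherever a positive function $\varphi$ satisfies $H^h\varphi=h$, we have
\begin{equation}
  \label{eq:ground}
  \varphi\,H^h(\varphi u)=(\cD_\varphi+h\varphi)u .
\end{equation}
Therefore
\begin{equation}
  g^h(x,y)=\frac{G^h(x,y)}{\psi^h_x\psi^h_y}
\end{equation}
is the Green's function of $\cD_{\psi^h}+h\psi^h$. It is a symmetric and
positive semidefinite kernel.

\subsection{A priori bounds}

The only regularity estimate that we need is the following. It is proved
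in Appendix~\ref{app:max}.

\begin{lemma}
  \label{lem:max}
  Let $B=B(x,r)$ with $r\geq1$, let $\varphi>0$, and let $a\geq0$. Suppose
  that $\cD_\varphi v\leq a(1+\varphi)/r^2$ at every point of $B$ where
  $v>0$. Then, with $C=C(d,\beta)$,
  \begin{equation}
    v(x)\leq a+C\,N(\varphi,B)^{4d}\bigl(\av_B\sqrt{v_+}\bigr)^2
    \leq a+C\,N(\varphi,B)^{4d}\av_B v_+ .
  \end{equation}
\end{lemma}

Let $\pi_r$ be the uniform probability measure on $B(0,r)$, and let
$T^h(r)=(\pi_r,g^h\pi_r)$.

\begin{lemma}
  \label{lem:apriori}
  For $1\leq p<\infty$, $r\geq1$ and $h\geq0$ we have
  $\|T^h(r)\|_p\leq C_pr^{2-d}$. Moreover, for $a>1$ and $r\geq3a$,
  \begin{equation}
    \label{eq:apriori}
    \max\bigl\{g^h(x,y):x,y\in B(0,r),\ |x-y|\geq r/a\bigr\}
    \leq C_a\,N(\psi^h,B(0,2r))^{8d}\,T^h(2r).
  \end{equation}
  In particular, the left-hand side has $L^p$ norm at most
  $C_{a,p}r^{2-d}$.
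\end{lemma}

\begin{proof}
  Let $J$ be the gradient of $(-\Delta)^{-1}\pi_r$, where $\Delta$ is the
  lattice Laplacian. Then
  $\sum_eJ_e^2=(\pi_r,(-\Delta)^{-1}\pi_r)\leq Cr^{2-d}$. Let
  $c_{ij}=\beta\psi^h_i\psi^h_j$, and let $v$ solve
  $(\cD_{\psi^h}+h\psi^h)v=\pi_r$ in a large finite set $U$, with $v=0$
  outside $U$. Then
  \[
    (\pi_r,v)^2=\Bigl(\sum_eJ_e\nabla_ev\Bigr)^2
    \leq\sum_e\frac{J_e^2}{c_e}\,\sum_ec_e(\nabla_ev)^2
    \leq(\pi_r,v)\sum_e\frac{J_e^2}{c_e}.
  \]
  Letting $U\uparrow\Z^d$ gives $T^h(r)\leq\sum_eJ_e^2/c_e$, and the first
  claim follows from the moment bounds. Away from the diagonal,
  $\cD_{\psi^h}g^h\leq0$ in each variable. Applying Lemma~\ref{lem:max} in
  the first variable on $B(x,r/3a)$, and then in the second on $B(y,r/3a)$,
  gives \eqref{eq:apriori}.
\end{proof}

\subsection{The homogenised equation}

\paragraph{The corrector}
Let $\nabla_lf(x)=f(x+e_l)-f(x)$ and $c_l(x)=\beta\psi_x\psi_{x+e_l}$.
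These conductances are ergodic, their law is invariant under lattice
symmetries, and they have all positive and negative moments. By
\cite[Section~2]{ADS15} there is a decomposition
$x_k=\Phi^k(x)+\chi^k(x)$ of the coordinate functions such that, almost
surely,
\begin{equation}
  \label{eq:corrector}
  \cD_\psi\Phi^k=0,\qquad \max_{B(0,r)}|\chi^k|=o(r).
\end{equation}
The gradients of $\Phi^k$ are shift-covariant functions of $\psi$, and
\begin{equation}
  \label{eq:sigma}
  \bE\bigl[c_l\nabla_l\Phi^k\bigr]
  =\sum_{i=1}^d\bE\bigl[c_i\nabla_i\Phi^k\nabla_i\Phi^l\bigr]
  =\sigma^2\delta_{kl}
\end{equation}
for some $\sigma\in(0,\infty)$. This defines $\sigma$. By H\"older's
inequality, $c_l\nabla_l\Phi^k\in L^{3/2}(\bP)$.

\paragraph{Rescaling}
Let $h_n\geq0$ and $\ell_n\to\infty$ satisfy
$h_n\ell_n^2\to\kappa\in[0,\infty)$. Write $\varphi_n=\psi^{h_n}$ and
$\rho_n=\varphi_n/\psi$. At the $n$th step we identify a lattice function
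$f$ with the function $x\mapsto f(\lfloor\ell_nx\rfloor)$ on $\R^d$. By
Corollary~\ref{cor:field}(a), stationarity and the ergodic theorem, there is
a deterministic subsequence along which, almost surely, for all
$p\in(1,\infty)$ and $q\in\Z$,
\begin{equation}
  \label{eq:hyp}
  \begin{gathered}
    \rho_n^{\pm1}\to1\ \text{in }L^p_{\rm loc},\qquad
    (\psi_x)^q\to\bE(\psi_0)^q\ \text{weakly in }L^p_{\rm loc},\\
    c_l\nabla_l\Phi^k\to\sigma^2\delta_{kl}\ \text{weakly in }L^{3/2}_{\rm loc}.
  \end{gathered}
\end{equation}
Consequently $N(\varphi_n,\cdot)$ converges on every rescaled ball to
$N_0=\bE[(\psi_0)^{4d}+(\psi_0)^{-4d}]$.

\begin{lemma}
  \label{lem:compact}
  Fix a realisation satisfying \eqref{eq:corrector} and \eqref{eq:hyp}. Let
  $\Omega\subset\R^d$ be open and $F\in C_c^\infty(\R^d)$. Suppose that on
  each compact subset of $\Omega$, for large $n$, the lattice functions $u_n$
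  are uniformly bounded and satisfy
  \[
    \ell_n^2(\cD_{\varphi_n}+h_n\varphi_n)u_n=F(\cdot/\ell_n).
  \]
  Then a subsequence of $u_n$ converges locally uniformly in $\Omega$ to a
  continuous distributional solution of $(-\sigma^2\Delta+\kappa)u=F$.
\end{lemma}

\begin{proof}
  We omit the index $n$ on $\ell$ and $h$. Let $w_n=\rho_nu_n$ and
  $k_n=\ell^2\zeta^{h}\psi^2\rho_n\geq0$, where $\psi^2$ is the square of
  $\psi$. Since $H^h=H^0+\zeta^h$, \eqref{eq:ground} gives
  \begin{equation}
    \label{eq:two}
    \ell^2\cD_\psi\rho_n=h\ell^2\psi-k_n,\qquad
    \ell^2\cD_\psi w_n=F/\rho_n-k_nu_n .
  \end{equation}

  \smallskip\noindent\emph{Step 1: compactness.}
  Let $f_n$ denote either $\rho_n$ or $w_n$. We claim that for compact
  $Q\subset\Omega$,
  \begin{equation}
    \label{eq:bounds}
    \sum_{x\in\ell Q}\Bigl(\sum_lc_l(\nabla_lf_n)^2+|\cD_\psi f_n|\Bigr)
    =O(\ell^{d-2}).
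  \end{equation}
  By \eqref{eq:two}, $\rho_n\cD_\psi\rho_n\leq h\varphi_n$ and
  $w_n\cD_\psi w_n\leq\ell^{-2}|Fu_n|$. The gradient bound therefore follows
  from \eqref{eq:energy} with a smooth cutoff $\theta(\cdot/\ell)$. By the
  Cauchy--Schwarz inequality, it implies that the sums over $\ell Q$ of
  $|\nabla_lf_n|$ and of $c_l|\nabla_lf_n|$ are $O(\ell^{d-1})$. Testing the
  first equation in \eqref{eq:two} with a cutoff now shows that $k_n$ is
  bounded in $L^1_{\rm loc}$. This gives the rest of \eqref{eq:bounds}.

  In particular, $w_n$ is locally bounded in $BV$ and in every $L^p$. Along a
  subsequence, $w_n$ and $u_n=w_n/\rho_n$ converge in every
  $L^p_{\rm loc}(\Omega)$ to the same locally bounded function $u$.

  \smallskip\noindent\emph{Step 2: the second-order term.}
  Let $f$ be the limit of $f_n$. We show that
  $\ell^2\cD_\psi f_n\to-\sigma^2\Delta f$ as distributions. Let
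  $\theta\in C_c^\infty(\Omega)$ and $\vartheta_k=(\partial_k\theta)(\cdot/\ell)$.
  Summing by parts and using $\delta_{kl}=\nabla_l\Phi^k+\nabla_l\chi^k$,
  \[
    \ell^{2-d}\sum_x\theta(x/\ell)\,\cD_\psi f_n
    =\ell^{1-d}\sum_{x,k,l}c_l\nabla_lf_n\,
    (\nabla_l\Phi^k+\nabla_l\chi^k)\,\vartheta_k+o(1).
  \]
  By \eqref{eq:corrector} and \eqref{eq:bounds},
  \[
    \sum_{x,l}c_l\nabla_lf_n\nabla_l\chi^k\,\vartheta_k
    =\sum_x\chi^k\vartheta_k\,\cD_\psi f_n
    -\sum_{x,l}c_l\nabla_lf_n\,\chi^k(x+e_l)\nabla_l\vartheta_k
    =o(\ell^{d-1}).
  \]
  Since $\cD_\psi\Phi^k=0$,
  \[
    \ell^{1-d}\sum_{x,l}c_l\nabla_lf_n\nabla_l\Phi^k\,\vartheta_k
    =-\ell^{1-d}\sum_{x,l}c_l\nabla_l\Phi^k\,f_n(x+e_l)\nabla_l\vartheta_k
    \longrightarrow-\sigma^2\int f\,\partial_k^2\theta .
  \]
  The limit uses \eqref{eq:hyp} and the strong convergence of $f_n$ in
  $L^3_{\rm loc}$. Summing over $k$ proves the claim.

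  For $f_n=\rho_n$ we have $f=1$. Since $\bE\psi_0=1$, \eqref{eq:two} shows
  that the positive measures $k_n\,dx$ converge weakly to $\kappa\,dx$ in
  $\Omega$. For $f_n=w_n$ we get $k_nu_n\to F+\sigma^2\Delta u$. Locally
  $|k_nu_n|\leq Ck_n$, so $\Delta u$ is locally bounded. Hence $u$ has a
  continuous version.

  \smallskip\noindent\emph{Step 3: uniform convergence.}
  Let $x_n/\ell\to z\in\Omega$, and let $s>0$ be small. On $B(x_n,s\ell)$ the
  functions $v=\pm(u_n-u(z))$ satisfy the hypothesis of Lemma~\ref{lem:max}
  with $\varphi=\varphi_n$ and $a=Cs^2$. Therefore, with $C$ independent of
  $s$,
  \[
    \limsup_n|u_n(x_n)-u(z)|\leq Cs^2+C\sup_{|z'-z|\leq2s}|u(z')-u(z)| .
  \]
  Letting $s\to0$ shows that $u_n\to u$ locally uniformly. It follows that
  $k_nu_n\to\kappa u$ weakly, and so $\kappa u=F+\sigma^2\Delta u$.
\end{proof}

\subsection{Convergence of the Green's function}

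\begin{proposition}
  \label{prop:green}
  Let $h_n\geq0$ and $\ell_n\to\infty$, with $h_n\ell_n^2$ bounded. For every
  $a>1$,
  \[
    \max\Bigl\{\Bigl|\frac{g^{h_n}(x,y)}{Y_{h_n}(x-y)}-1\Bigr|:
    x,y\in B(0,a\ell_n),\ |x-y|\geq\ell_n/a\Bigr\}\longrightarrow0
    \quad\text{in probability}.
  \]
\end{proposition}

\begin{proof}
  By passing to subsequences we may assume that $h_n\ell_n^2\to\kappa$ and
  that \eqref{eq:hyp} holds. We again omit some indices. Let
  \[
    Z_n=\ell^{d-2}\sum_{k\geq0}2^{k/2}\,T^{h}(2^k\ell).
  \]
  By Lemma~\ref{lem:apriori} and $d\geq3$, $\bE Z_n\leq C$. It thus suffices
  to show that, for each $M$, the maximum multiplied by $1_{Z_n\leq M}$ tends
  to zero almost surely. Note that $Y_h(\ell x)=\ell^{2-d}Y_{h\ell^2}(x)$. So
  fix a realisation, and a subsequence along which $Z_n\leq M$,
  $x_n/\ell\to x$ and $y_n/\ell\to y\neq x$. We must find a further
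  subsequence along which $\ell^{d-2}g^h(x_n,y_n)\to Y_\kappa(x-y)$.

  Let $0\leq F\in C_c^\infty(\R^d)$, and let
  $v_n(i)=\ell^{-2}\sum_jg^h(i,j)F(j/\ell)$. The Cauchy--Schwarz inequality
  for the kernel $g^h$ and the bound $Z_n\leq M$ give
  \begin{equation}
    \label{eq:vdecay}
    \av_{B(0,2^k\ell)}v_n\leq C_FM\,2^{-k/4},\qquad k\geq0 .
  \end{equation}
  By Lemma~\ref{lem:max} the $v_n$ are locally uniformly bounded, so
  Lemma~\ref{lem:compact} applies with $\Omega=\R^d$. If $v$ is a limit
  point, then $|v-Y_\kappa*F|$ is subharmonic. By \eqref{eq:vdecay} its
  averages over large balls tend to zero, so it vanishes. Hence
  $v_n\to Y_\kappa*F$ locally uniformly.

  Next let $u_n=\ell^{d-2}g^h(\cdot,y_n)$. By \eqref{eq:apriori} these
  functions are locally uniformly bounded in $\Omega=\R^d\setminus\{y\}$. By
  Lemma~\ref{lem:compact}, a subsequence converges locally uniformly there to
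  a continuous $u$. For $F$ as above with support in $\Omega$, the symmetry of
  $g^h$ gives
  \[
    \int uF=\lim_n\ell^{-d}\sum_iu_n(i)F(i/\ell)=\lim_nv_n(y_n)=(Y_\kappa*F)(y).
  \]
  Thus $u=Y_\kappa(\cdot-y)$, and $u_n(x_n)\to Y_\kappa(x-y)$.
\end{proof}

\begin{corollary}
  \label{cor:local}
  If $|j_n|\to\infty$ and $h_n|j_n|^2$ is bounded, then
  $\Gamma_{h_n}(j_n)/Y_{h_n}(j_n)\to1$.
\end{corollary}

\begin{proof}
  Take $\ell_n=|j_n|$. By Proposition~\ref{prop:green} and
  Lemma~\ref{lem:apriori}, $g^{h}(0,j)/Y_h(j)\to1$ in $L^2$. Since
  $\Gamma_h(j)=\bE[\psi_0^h\psi_j^hg^h(0,j)]$, \eqref{eq:ward} gives
  \[
    \Gamma_h(j)/Y_h(j)=\bE\psi^h_0\psi^h_j+o(1)=1+\Gamma_h(j)+o(1).
  \]
  Finally, $\Gamma_h(j)\leq C|j|^{2-d}\to0$ by Lemma~\ref{lem:apriori}.
\end{proof}

\section{Decay beyond the correlation length}
\label{sec:decay}

In this section we treat distances much larger than $1/m$. Fix
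$\eps\in(0,\frac1{10})$. The remaining parameters are chosen in the
following order: $A$ large, then $\delta>0$ small, then $c_0>0$ small, and
finally $h>0$ small. The block scale is
\[
  \ell=A/m .
\]
Let $\cY(r)$ be the value at distance $r$ of the Green's function of
$-\Delta+1$ on $\R^d$. It is decreasing, and $\log\cY(r)=-r+o(r)$ as
$r\to\infty$. The value of $Y_h$ at distance $s\ell$ is
\begin{equation}
  \label{eq:Ups}
  \Upsilon(s)=\sigma^{-2}m^{d-2}\cY(As).
\end{equation}
For fixed $s,s'>0$ the ratio $\Upsilon(s')/\Upsilon(s)$ does not depend on
$h$, and it equals $e^{-(s'-s+o(1))A}$ as $A\to\infty$.

\subsection{Good blocks}

\begin{definition}
  \label{def:good}
  Let $z\in\Z^d$ and $U=B(z,5\ell)$. A \emph{witness} for $z$ is a positive
  function $\varphi$ on $U\cup\partial U$ such that $H^h\varphi=h$ in $U$,
  and
  \begin{enumerate}
  \item[(i)] $N(\varphi,U)<2N_0$ and $\varphi_z>c_0$;
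  \item[(ii)] for all $x,y\in B(z,3\ell)$ with
    $\eps\ell/2\leq|x-y|\leq3\ell/2$,
    \[
      \tfrac14Y_h(x-y)<\frac{G^h_U(x,y)}{\varphi_x\varphi_y}<2Y_h(x-y).
    \]
  \end{enumerate}
  The site $z$ is \emph{good} if it has a witness.
\end{definition}

\begin{lemma}
  \label{lem:good}
  The event that $z$ is good depends only on $V^h_U$, and it has probability
  at least $1-\delta$.
\end{lemma}

\begin{proof}
  A solution of $H^h\varphi=h$ in $U$ is a continuous function of $V^h_U$ and
  of its own values on $\partial U$. As the inequalities are strict, the
  existence of a witness is an open condition on $V^h_U$.

  We check that $\psi^h$ is a witness with probability at least $1-\delta$,
  and may take $z=0$. By the moment bounds, $\bP(\psi^h_0\leq c_0)\leq\delta/2$
  for small $c_0$. By Corollary~\ref{cor:field}(a) and the ergodic theorem,
  $N(\psi^h,U)\to N_0$ in probability as $h\downarrow0$. The maximum principle
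  gives
  \[
    g^h(x,y)-\max_{x'\in\partial U}g^h(x',y)
    \leq\frac{G_U^h(x,y)}{\psi^h_x\psi^h_y}\leq g^h(x,y).
  \]
  For the points in (ii) we have $|x'-y|\geq2\ell$, and
  $2\Upsilon(2)\leq\frac14\Upsilon(\frac32)$ when $A$ is large. By
  Proposition~\ref{prop:green}, (ii) therefore holds with probability tending
  to one.
\end{proof}

\begin{lemma}
  \label{lem:contract}
  Let $\varphi$ be a witness for $z$, let $x\in B(z,3\ell/2)$, and let
  $B=B(x,\ell)$.
  \begin{enumerate}
  \item[(a)] If $(\cD_\varphi+h\varphi)v=0$ in $B$, then
    $v(x)\leq e^{-(1-3\eps)A}\max_{\partial B}v_+$.
  \item[(b)] If $\varphi'\geq0$ on $B\cup\partial B$ and $H^h\varphi'=h$ in
    $B$, then $\varphi'_x\geq\frac12\varphi_x$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $S=B(x,(1+2\eps)\ell)\setminus B(x,(1+\eps)\ell)$, and let
  $b(i)=\sum_{y\in S}G_U^h(i,y)/(\varphi_i\varphi_y)$. Then
  $(\cD_\varphi+h\varphi)b=0$ in $B$, and $b(x)\leq C\ell^d\Upsilon(1)$ by
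  (ii). For each $x'\in\partial B$, at least $c(\eps\ell)^d$ points of $S$ have
  distance between $\eps\ell/2$ and $2\eps\ell$ from $x'$. Hence
  $b(x')\geq c(\eps\ell)^d\Upsilon(2\eps)$. By the maximum principle,
  \[
    v(x)\leq C\eps^{-d}\,\frac{\Upsilon(1)}{\Upsilon(2\eps)}\,\max_{\partial B}v_+,
  \]
  which gives (a) for large $A$. For (b), apply (a) to
  $v=1-\varphi'/\varphi\leq1$.
\end{proof}

\subsection{Exit probabilities}

Let $u_R$ be the solution of
\begin{equation}
  (\cD_{\psi^h}+h\psi^h)u_R=0\ \text{ in }B(0,R),\qquad
  u_R=1\ \text{ outside }B(0,R).
\end{equation}
It is the probability that the Markov chain in the environment $\psi^h$
leaves $B(0,R)$ before it is killed, so $0<u_R\leq1$. By \eqref{eq:ground},
\begin{equation}
  \label{eq:uR}
  \psi^h(1-u_R)=h\,G^h_{B(0,R)}1 .
\end{equation}

\begin{proposition}
  \label{prop:exit}
  There is a $C_\eps$ such that $\|u_R(0)\|_4\leq C_\eps e^{-(1-8\eps)mR}$
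  for all small $h$ and all $R>0$.
\end{proposition}

\begin{proof}
  We may assume $R>\ell$, and we write $u=u_R$. Call $z$ \emph{regular} if it
  is good and $\av_{U}\psi^h\leq4$, where $U=B(z,5\ell)$.

  \smallskip\noindent\emph{Step 1: contraction near a regular site.}
  Let $z$ be regular with witness $\varphi$, let $x\in B(z,\ell)$, and suppose
  that $B=B(x,\ell)\subset B(0,R)$. We claim that
  \begin{equation}
    \label{eq:step}
    u(x)\leq e^{-(1-4\eps)A}\max_{\partial B}u .
  \end{equation}
  Let $\rho=\psi^h/\varphi$. By Lemma~\ref{lem:contract}(b),
  $\rho(x)\geq\frac12$. By \eqref{eq:ground},
  $(\cD_\varphi+h\varphi)(\rho-1)=0$ in $U$. For $y\in\partial B$,
  Lemma~\ref{lem:max} on $B(y,\ell)\subset U$ gives
  \[
    \rho(y)\leq1+C\bigl(\av_U\sqrt\rho\bigr)^2
    \leq1+C\,(\av_U\psi^h)(\av_U\varphi^{-1})\leq C_1,
  \]
  where $C_1$ depends only on $d$ and $\beta$. Since $H^h(\psi^hu)=0$ in $B$,
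  we also have $(\cD_\varphi+h\varphi)(\rho u)=0$ there.
  Lemma~\ref{lem:contract}(a) gives
  $u(x)\leq2C_1e^{-(1-3\eps)A}\max_{\partial B}u$, and \eqref{eq:step} follows
  for large $A$.

  \smallskip\noindent\emph{Step 2: a Peierls estimate.}
  Since $h|U|$ is of order $h^{1-d/2}$, we have $e^{-h|U|}\leq\delta$ for
  small $h$. Consider sites at mutual distance at least $11\ell$. Any $k$ of
  them all fail to be good with probability at most $\delta^k$, by
  Lemma~\ref{lem:good} and independence. Any $k$ of them all have
  $\av_U\psi^h>4$ with probability at most $\delta^k$, by
  Corollary~\ref{cor:field}(b) applied to the union of their balls. If $k$
  sites are all irregular, then at least half of them fail in the same way.
  This has probability at most $2(2\sqrt\delta)^k$.

  Consider the coarse lattice $\lfloor\ell/d\rfloor\Z^d$, in which two sites
  are adjacent if their distance is at most $4\ell$. Its degree is bounded in
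  terms of $d$. Hence at most $C^s$ connected sets of size $s$ contain the
  origin, and every finite set contains a fixed fraction of sites at mutual
  distance at least $11\ell$. Let $n=(R-\ell)/(\ell+1)$. Let $E$ be the event
  that every finite connected set $S\ni0$ with $|S|\geq n/3$ has at most
  $\eps|S|$ irregular sites. If $\delta$ is small in terms of $\eps$ and $A$,
  then
  \begin{equation}
    \label{eq:peierls}
    \bP(E^c)\leq\sum_{s\geq n/3}C^s(2\sqrt\delta)^{c\eps s}\leq e^{-4An}.
  \end{equation}

  \smallskip\noindent\emph{Step 3: iteration.}
  Let $x_0=0$. As long as $|x_k|\leq R-\ell$, let $x_{k+1}$ maximise $u$ on
  $\partial B(x_k,\ell)$. Since $h>0$ we have $u(x_{k+1})>u(x_k)$, so the
  sequence stops at some $x_M$ with $|x_M|>R-\ell$. For $k<M$ let $z_k$ be a
  coarse site nearest to $x_k$, so that $|x_k-z_k|<\ell$. The set
  $S=\{z_k:k<M\}$ is connected and contains the origin. Let $b$ be the number
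  of irregular sites in $S$, and let $f$ be the number of indices $k<M$ for
  which $z_k$ is regular.

  The intervals $[|x_k|,|x_k|+\ell+1]$, $k<M$, cover $[0,R-\ell]$. Those with
  a given value of $z_k$ lie in one interval of length $3(\ell+1)$. Therefore
  $|S|\geq n/3$ and $n\leq f+3b$. On $E$ we have $b\leq\eps|S|$ and
  $f\geq|S|-b\geq(1-\eps)|S|$. Hence $f\geq(1-3\eps)n$, and \eqref{eq:step}
  gives
  \[
    u(0)\leq e^{-(1-4\eps)Af}\leq e^{-(1-7\eps)An}\qquad\text{on }E .
  \]
  Together with \eqref{eq:peierls}, this shows that
  $\|u(0)\|_4\leq2e^{-(1-7\eps)An}$. To conclude, note that
  $An\geq(1-\eps)mR-A$ for small $h$.
\end{proof}

\subsection{Two-sided bounds}

\begin{proposition}
  \label{prop:twosided}
  There are $c_\eps,C_\eps>0$ such that, for all small $h$ and all
  $|j|\geq2\ell$,
  \begin{equation}
    c_\eps m^{d-2}e^{-(1+2\eps)m|j|}\leq\Gamma_h(j)
    \leq C_\eps m^{d-2}e^{-(1-8\eps)m|j|}.
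  \end{equation}
\end{proposition}

\begin{proof}
  \emph{Upper bound.}
  Let $M=\max_{y\in\partial B(j,1/m)}g^h(y,j)$. By Lemma~\ref{lem:apriori},
  $\|M\|_4\leq Cm^{d-2}$. The maximum principle, applied in finite volume
  before taking the limit, shows that $g^h(\cdot,j)\leq M$ outside $B(j,1/m)$.
  With $R=|j|-1/m-1$, a second application gives $g^h(0,j)\leq Mu_R(0)$.
  Therefore
  \[
    \Gamma_h(j)=\bE[\psi_0^h\psi_j^hg^h(0,j)]
    \leq\|\psi_0^h\|_4^2\,\|M\|_4\,\|u_R(0)\|_4,
  \]
  and Proposition~\ref{prop:exit} gives the claim.

  \smallskip\noindent\emph{Lower bound.}
  Let $n=\lceil|j|/(\ell-\sqrt d)\rceil\geq3$. For $0\leq k\leq n$ let $z_k$
  be a lattice point nearest to $kj/n$. For small $h$ we have
  $\ell/2\leq|z_{k+1}-z_k|\leq\ell$, and $|z_k-z_{k'}|\geq11\ell$ when
  $|k-k'|>30$. Thus the event that $z_k$ is good is independent of the family
  of such events with $|k'-k|>30$. The Lov\'asz local lemma
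  \cite[Lemma~5.1.1]{AS}, with all weights equal to $\frac12$, shows that for
  $\delta\leq2^{-61}$,
  \begin{equation}
    \label{eq:lll}
    \bP(z_0,\dots,z_n\text{ are good})\geq2^{-n-1}.
  \end{equation}

  On this event choose witnesses $\varphi^{(k)}$. Let $U_k=B(z_k,5\ell)$,
  $B_k=B(z_k,\eps\ell)$, $f=G^h(\cdot,j)$, and
  \[
    a_k=\min_{B_k}f/\varphi^{(k)} .
  \]
  Lemma~\ref{lem:contract}(b) at $z_n=j$ gives $\varphi_j^{(n-1)}\geq c_0/2$.
  Since $f\geq G^h_{U_{n-1}}(\cdot,j)$, property (ii) gives
  $a_{n-1}\geq\frac{c_0}8\Upsilon(1+\eps)$.

  Let $k<n-1$ and $\varphi=\varphi^{(k)}$. The function $v=f/\varphi\geq0$
  satisfies $(\cD_\varphi+h\varphi)v\geq0$ in $U_k$. By
  Lemma~\ref{lem:contract}(b), $v\geq\frac12a_{k+1}$ on $B_{k+1}$. We compare
  $v$ with
  \[
    v'(x)=G^h_{U_k}(x,z_{k+1})/(\varphi_x\varphi_{z_{k+1}}).
  \]
  This function solves the homogeneous equation in $U_k\setminus B_{k+1}$ and
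  vanishes outside $U_k$. By (ii), it is at most $2\Upsilon(\eps/2)$ at the
  points of $B_{k+1}$ adjacent to $U_k\setminus B_{k+1}$, and at least
  $\frac14\Upsilon(1+\eps)$ on $B_k$. For large $A$, the maximum principle
  yields
  \[
    a_k\geq\frac{\Upsilon(1+\eps)}{16\,\Upsilon(\eps/2)}\,a_{k+1}
    \geq2e^{-(1+\eps)A}a_{k+1}.
  \]
  Finally, $G^h(0,j)\geq c_0a_0$. Taking expectations and using
  \eqref{eq:lll},
  \[
    \Gamma_h(j)\geq\frac{c_0^2}{32}\,\Upsilon(1+\eps)\,e^{-(1+\eps)A(n-1)} .
  \]
  For small $h$ we have $(1+\eps)A(n-1)\leq(1+2\eps)m|j|$. By \eqref{eq:Ups},
  $\Upsilon(1+\eps)$ is a constant multiple of $m^{d-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  For $h>0$ we have $Y_h(j)=\sigma^{-2}m^{d-2}\cY(m|j|)$. By
  Proposition~\ref{prop:twosided} there is an $s_0=s_0(\eps)$ such that, for
  all small $h$,
  \[
    \bigl|\log(\Gamma_h(j)/Y_h(j))\bigr|\leq9\eps m|j|
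    \qquad\text{if }m|j|\geq s_0 .
  \]
  By Corollary~\ref{cor:local}, the left-hand side tends to zero as
  $|j|\to\infty$, uniformly over those $h\geq0$ with $m|j|\leq s_0$. As $\eps$
  is arbitrary, this proves \eqref{eq:main}. Dividing by $|j|$ gives
  \eqref{eq:mass}.
\end{proof}

\section{Application to truncated correlations}
\label{sec:gap}

In this section we deduce the decay of general correlations from the fact
that $\psi^h$ is exponentially close to a local function of the potential.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
  Let $\mu=(1-\eps/2)m$. Constants in this proof may depend on $h$, $\eps$,
  $F$ and $F'$. By \eqref{eq:uR}, $\psi_0^h(1-u_R(0))$ is a function of
  $V^h_{B(0,R)}$. By Proposition~\ref{prop:exit}, applied with $\eps/16$, its
  $L^2$ distance from $\psi^h_0$ is at most $Ce^{-\mu R}$. The same holds at
  every site. Let $\mathcal F_r$ be the $\sigma$-algebra generated by
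  $V^h_{B(0,r)}$, so that $\mathcal F_0$ is trivial. Since $F$ is Lipschitz,
  \[
    \bigl\|F(\psi^h)-\bE[F(\psi^h)\,|\,\mathcal F_r]\bigr\|_2\leq Ce^{-\mu r}.
  \]
  Hence $F(\psi^h)-\bE F(\psi^h)=\sum_{r\geq1}F_r$, where the martingale
  difference $F_r$ is a centred function of $V^h_{B(0,r)}$ with
  $\|F_r\|_2\leq Ce^{-\mu r}$. Decompose $F'(\psi^h_{j+\cdot})$ in the same way,
  using balls centred at $j$. If $r+s\leq|j|-1$, then $F_r$ and $F'_s$ are
  independent. The covariance is therefore bounded in absolute value by
  \[
    C\sum_{r+s>|j|-1}e^{-\mu(r+s)}\leq Ce^{-(1-\eps)m|j|}.\qedhere
  \]
\end{proof}

\section{Application to moderate deviations of the VRJP}
\label{sec:mdp}

In this section we estimate the Laplace transform of the exit time
$\tau_R$ of the VRJP from $B(0,R)$, and then invert it.

\begin{lemma}
  \label{lem:laplace}
  If $h\to0$ and $mR\to\infty$, then
  $\log\mathbb E_0e^{-h\tau_R}=-(1+o(1))mR$.
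\end{lemma}

\begin{proof}
  Sum the first identity of Lemma~\ref{lem:rep} over $j$, and use
  \eqref{eq:uR}. This gives
  $\mathbb E_0e^{-h\tau_R}=\bE[\psi^h_0u_R(0)]$, so the upper bound follows
  from Proposition~\ref{prop:exit}. By \eqref{eq:Gamma},
  $\mathbb E_0e^{-h\tau_R}\geq h\sum_{|j|\geq R}\Gamma_h(j)$. At least
  $cm^{-d}$ lattice points satisfy $R\leq|j|\leq R+2/m$, and $hm^{-2}=\sigma^2$.
  The lower bound now follows from Proposition~\ref{prop:twosided}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mdp}]
  Let $a=R^2/t\to\infty$ and $Z=\tau_R/t$. The event in the theorem is
  $\{Z\leq1\}$. For $\lambda>0$ take $h=\lambda R^2/t^2\to0$, so that
  $mR=a\sqrt\lambda/\sigma$. Lemma~\ref{lem:laplace} gives
  \begin{equation}
    \label{eq:cumulant}
    a^{-1}\log\mathbb E_0e^{-a\lambda Z}\longrightarrow-\sqrt\lambda/\sigma .
  \end{equation}
  Markov's inequality with $\lambda=1/(4\sigma^2)$ gives the upper bound.

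  For the lower bound let $\lambda>1/(4\sigma^2)$, and tilt the law of $Z$ by
  $e^{-a\lambda Z}$. The limit in \eqref{eq:cumulant} is differentiable in
  $\lambda$. By the exponential Markov inequality, $Z$ therefore converges in
  probability under the tilted law to $z=1/(2\sigma\sqrt\lambda)<1$. Undoing
  the tilt,
  \[
    \liminf a^{-1}\log\mathbb P_0(Z\leq1)
    \geq-\frac{\sqrt\lambda}{\sigma}+\lambda z=-\frac{\sqrt\lambda}{2\sigma}.
  \]
  Now let $\lambda\downarrow1/(4\sigma^2)$.
\end{proof}

\appendix

\section{The local maximum principle}
\label{app:max}

This appendix proves Lemma~\ref{lem:max} by De Giorgi's method. Estimates
of this type for degenerate conductances appear in~\cite{ADS15,ADS16}. We
give a proof in order to include the source term.

\begin{lemma}
  \label{lem:density}
  There is a $c_1=c_1(d,\beta)>0$ with the following property. Let
  $B=B(y,s)$ with $s>0$, let $N=N(\varphi,B)$, and let $M>0$. Suppose that
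  $v\leq M$ on $B$, and that $\cD_\varphi v\leq M(1+\varphi)/s^2$ on
  $B\cap\{v>0\}$. If $|B\cap\{v>M/4\}|\leq c_1N^{-2d}|B|$, then $v(y)\leq M/2$.
\end{lemma}

\begin{proof}
  Note that $N\geq2$. If $s<4$ and $c_1$ is small, then $B\cap\{v>M/4\}$ is
  empty. So let $s\geq4$, and define
  \[
    s_k=\tfrac s4(1+2^{-k}),\quad l_k=\tfrac M4(2-2^{-k}),\quad
    S_k=B(y,s_k)\cap\{v>l_k\},\quad \alpha_k=|S_k|/|B| .
  \]
  Let $c_{ij}=\beta\varphi_i\varphi_j$. All edges that meet $S_k$ lie in $B$,
  so H\"older's inequality gives
  \begin{equation}
    \label{eq:holder}
    \sum_{e\text{ meets }S_k}(c_e+c_e^{-1})+\sum_{i\in S_k}(1+\varphi_i)
    \leq Cs^dN\alpha_k^{1-1/(2d)} .
  \end{equation}
  Let $\theta$ be a cutoff with values in $[0,1]$ that equals $1$ on
  $B(y,s_{k+1})$, vanishes outside $B(y,s_k)$, and has Lipschitz constant
  $2^{k+3}/s$. Let $u=(v-l_k)_+$ and $f=\theta u$, which is supported in $S_k$.
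  Where $u>0$ we have $\cD_\varphi u\leq\cD_\varphi v$. By \eqref{eq:energy}
  and \eqref{eq:holder},
  \[
    \sum_ec_e(\nabla_ef)^2\leq C4^kM^2s^{d-2}N\alpha_k^{1-1/(2d)} .
  \]
  On $S_{k+1}$ we have $f\geq2^{-k-3}M$. The Sobolev inequality
  $\|f\|_{\ell^{d/(d-1)}}\leq C\sum_e|\nabla_ef|$ on $\Z^d$, the
  Cauchy--Schwarz inequality and \eqref{eq:holder} now give
  \[
    2^{-k-3}M|S_{k+1}|^{(d-1)/d}\leq C\sum_e|\nabla_ef|
    \leq C2^kMs^{d-1}N\alpha_k^{1-1/(2d)} .
  \]
  Equivalently,
  $\alpha_{k+1}\leq(C4^kN)^{d/(d-1)}\alpha_k^{1+1/(2d-2)}$. If
  $\alpha_0\leq c_1N^{-2d}$ with $c_1$ small, induction shows that
  $\alpha_k\leq4^{-2dk}\alpha_0$. Hence $S_k$ is eventually empty, and
  $v(y)\leq M/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
  We may assume $v(x)>a$. Let $N=N(\varphi,B)$ and $b=2d+4d^2$, and define
  $\tau\in(0,1)$ by $(1-\tau)^{-b}=\frac32$. Let $y$ maximise
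  $v(y)(r-|y-x|)^b$ over $B$. Set $s=\tau(r-|y-x|)$ and $M=\frac32v(y)$. By the
  choice of $y$,
  \[
    v\leq M\ \text{ on }B(y,s),\qquad M\geq v(x)>a,\qquad
    M(s/r)^b\geq\tau^bv(x).
  \]
  In particular, $\cD_\varphi v\leq M(1+\varphi)/s^2$ on $B(y,s)\cap\{v>0\}$.
  Since $v(y)>M/2$, the density hypothesis of Lemma~\ref{lem:density} must
  fail. As $N(\varphi,B(y,s))\leq C(r/s)^dN$, it follows that
  \[
    \av_B\sqrt{v_+}\geq c\sqrt M\,(s/r)^{d+2d^2}N^{-2d}
    \geq c\sqrt{v(x)}\,N^{-2d}.
  \]
  Squaring gives the first inequality of the lemma. The second is Jensen's
  inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H. Spencer.
\emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.

\bibitem{ADS15} S.~Andres, J.-D. Deuschel, and M.~Slowik.
Invariance principle for the random conductance model in a degenerate
ergodic environment. \emph{Ann. Probab.} 43, 2015. arXiv:1306.2521.

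\bibitem{ADS16} S.~Andres, J.-D. Deuschel, and M.~Slowik.
Harnack inequalities on weighted graphs and some applications to the random
conductance model. \emph{Probab. Theory Related Fields} 164, 2016.

\bibitem{BHS19} R.~Bauerschmidt, T.~Helmuth, and A.~Swan.
Dynkin isomorphism and Mermin--Wagner theorems for hyperbolic sigma models
and recurrence of the two-dimensional vertex-reinforced jump process.
\emph{Ann. Probab.} 47, 2019.

\bibitem{BHS} R.~Bauerschmidt, T.~Helmuth, and A.~Swan.
The geometry of random walk isomorphism theorems.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021. arXiv:1904.01532.

\bibitem{BLPS} Q.~Berger, A.~Legrand, R.~Poudevigne, and C.~Sabot.
A random polymer approach to the weak disorder phase of the vertex
reinforced jump process. arXiv:2503.10209.

\bibitem{CM} D.~Cioranescu and F.~Murat.
A strange term coming from nowhere. In \emph{Topics in the Mathematical
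Modelling of Composite Materials}, Birkh\"auser, 1997.

\bibitem{DMR} M.~Disertori, F.~Merkl, and S.~W.~W. Rolles.
A supersymmetric approach to martingales related to the vertex-reinforced
jump process. arXiv:1511.07157.

\bibitem{DS} M.~Disertori and T.~Spencer.
Anderson localization for a supersymmetric sigma model.
\emph{Comm. Math. Phys.} 300, 2010.

\bibitem{DSZ} M.~Disertori, T.~Spencer, and M.~R. Zirnbauer.
Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model.
\emph{Comm. Math. Phys.} 300, 2010.

\bibitem{Ger} T.~G\'erard.
Representations of the vertex reinforced jump process as a mixture of Markov
processes on $\Z^d$ and infinite trees. arXiv:1903.10037.

\bibitem{Junk} S.~Junk.
New characterization of the weak disorder phase of directed polymers in
bounded random environments. \emph{Comm. Math. Phys.} 389, 2022.

\bibitem{KMZ} E.~Kosygina, T.~S. Mountford, and M.~P.~W. Zerner.
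Lyapunov exponents of Green's functions for random potentials tending to
zero. arXiv:0903.4928.

\bibitem{LW} G.~Letac and J.~Weso{\l}owski.
Multivariate reciprocal inverse Gaussian distributions from the
Sabot--Tarr\`es--Zeng integral. \emph{J. Multivariate Anal.} 175, 2020.

\bibitem{MM1} T.~Mountford and J.-C. Mourrat.
Lyapunov exponents of random walks in small random potential: the lower
bound. arXiv:1206.6568.

\bibitem{MM2} T.~Mountford and J.-C. Mourrat.
Lyapunov exponents of random walks in small random potential: the upper
bound. arXiv:1404.7051.

\bibitem{Pou} R.~Poudevigne-Auboiron.
Monotonicity and phase transition for the VRJP and the ERRW.
\emph{J. Eur. Math. Soc.} 26, 2024. arXiv:1911.02181.

\bibitem{Rap} V.~Rapenne.
About the asymptotic behaviour of the martingale associated with the vertex
reinforced jump process on trees and $\Z^d$. arXiv:2207.12683.

\bibitem{ST} C.~Sabot and P.~Tarr\`es.
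Edge-reinforced random walk, vertex-reinforced jump process and the
supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17, 2015.

\bibitem{STZ} C.~Sabot, P.~Tarr\`es, and X.~Zeng.
The vertex reinforced jump process and a random Schr\"odinger operator on
finite graphs. \emph{Ann. Probab.} 45, 2017.

\bibitem{SZ} C.~Sabot and X.~Zeng.
A random Schr\"odinger operator associated with the vertex reinforced jump
process on infinite graphs. \emph{J. Amer. Math. Soc.} 32, 2019.

\bibitem{Zir} M.~R. Zirnbauer.
Fourier analysis on a hyperbolic supermanifold with constant curvature.
\emph{Comm. Math. Phys.} 141, 1991.

\end{thebibliography}

\end{document}
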